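\documentclass{article}

\usepackage[margin=1.1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage[numbers]{natbib}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{booktabs}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\cS}{\mathcal{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Balance}{\textsc{Balance}}
\newcommand{\Certify}{\textsc{Certify}}
\newcommand{\Try}{\textsc{Try}}
\newcommand{\Search}{\textsc{Search}}

\title{A Strongly Polynomial Algorithm for\\ Discounted Markov Decision Processes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Policy iteration and policy mirror descent solve a discounted Markov Decision Process (MDP) at a linear rate given by the discount factor $\gamma$, and for these methods the rate is tight. The known polynomial bounds for finding an exactly optimal policy all depend on $\gamma$ or on the number of digits in the input. We show that neither dependence is necessary. We give a deterministic algorithm that finds all optimal actions of any finite discounted MDP with a number of arithmetic operations polynomial in the number of state-action pairs alone, and whose intermediate numbers have polynomial size. Discounted MDPs can therefore be solved in strongly polynomial time when the discount factor is part of the input. The algorithm tracks how often each action can be used by a near-optimal policy. Its main step approximates the largest flow below given capacities by an iteration that contracts on a logarithmic scale, at a rate that does not depend on the transition probabilities. We extend the result to Blackwell-optimal policies, and hence to general multichain MDPs under the average-reward criterion.
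\end{abstract}

\section{Introduction}

Computing an optimal policy of a tabular discounted Markov Decision Process (MDP) is the basic problem of dynamic programming \citep{Puterman}. Value iteration and policy iteration (PI) reduce the error by a factor $\gamma$ per iteration. Johnson, Pike-Burke and Rebeschini \citep{JPR} showed that the whole family of policy mirror descent (PMD) methods attains this $\gamma$-rate with exact policy evaluation, and that no choice of step-sizes improves on it in the early iterations. The guarantees for all these methods thus scale with the horizon $1/(1-\gamma)$.

That lower bound concerns a family of algorithms, and it leaves open whether the horizon measures the difficulty of the problem itself. PI stops at an optimal policy after a number of iterations polynomial in the size of the MDP and in the horizon \citep{Ye11,HMZ,Scherrer}. It can need exponentially many when $\gamma$ is close to $1$ \citep{Hollanders,ZhongYe}. Interior point methods reduce the dependence on the horizon to a logarithm \citep{Ye05}, and general linear programming algorithms replace it by a dependence on the number of digits in the input \citep{Khachiyan}. This leads to a question that has been raised repeatedly \citep{LDK,Ye11,PostYe}, and that is a prominent special case of Smale's ninth problem \citep{Smale}:

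\medskip
\textit{Can every discounted MDP be solved exactly with a number of arithmetic operations that is polynomial in the numbers of states and actions, whatever the discount factor, the transition probabilities and the rewards?}
\medskip

\noindent We answer this question positively. Our contributions are the following, and Table \ref{tab:comparison} places them among earlier results.
\begin{itemize}
\item Theorem \ref{thm:main} gives a deterministic, strongly polynomial algorithm that returns the set of all optimal actions of a discounted MDP. To our knowledge, the best earlier bound in terms of the numbers of states and actions alone was subexponential, and it required randomisation \citep{Kalai,MSW}.
\item Theorem \ref{thm:balance} shows that the largest flow through each action, subject to capacities on all actions, can be approximated in strongly polynomial time. The approximation factor depends only on the size of the MDP. The theorem rests on the fact that an approximately balanced flow is close to an exactly balanced one on a logarithmic scale, however small the transition probabilities are.
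\item We reduce exact optimisation to this approximation problem. The reduction has to guess which actions are suboptimal. We show that keeping the actions in a list, ordered by when their estimated flow last grew substantially, produces a correct guess within quadratically many rounds (Section \ref{sec:analysis}).
\item Theorem \ref{thm:blackwell} gives a strongly polynomial algorithm for Blackwell-optimal policies. It covers the average-reward criterion with no assumption on the chain structure.
\end{itemize}
These are results on complexity. The degree of the polynomial is large and we have not tried to reduce it.

\begin{table}[t]
\centering
\caption{Guarantees for discounted MDPs with $m$ state-action pairs. The last three columns refer to the bound on the number of arithmetic operations. For PMD the bound is for a fixed accuracy.}
\label{tab:comparison}
\small
\begin{tabular}{lccccc}\toprule
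 & Stochastic & Exact & Polynomial & Independent & Independent of \\
 & transitions & solution & in $m$ & of $\gamma$ & digits of $p$ and $r$\\\midrule
PMD \citep{JPR} & $\checkmark$ & $\times$ & $\checkmark$ & $\times$ & $\checkmark$ \\
PI \citep{Ye11,HMZ,Scherrer} & $\checkmark$ & $\checkmark$ & $\checkmark$ & $\times$ & $\checkmark$ \\
Interior point \citep{Ye05} & $\checkmark$ & $\checkmark$ & $\checkmark$ & $\times$ & $\checkmark$ \\
Random facet \citep{Kalai,MSW} & $\checkmark$ & $\checkmark$ & $\times$ & $\checkmark$ & $\checkmark$ \\
Deterministic MDPs \citep{MTZ,PostYe} & $\times$ & $\checkmark$ & $\checkmark$ & $\checkmark$ & $\checkmark$ \\
This work & $\checkmark$ & $\checkmark$ & $\checkmark$ & $\checkmark$ & $\checkmark$ \\\bottomrule
\end{tabular}
\end{table}

\section{Related work}

\subsection{Convergence rates and exact algorithms for MDPs}

Linear convergence of unregularised PMD was proved by \cite{Xiao}, and the dimension-free $\gamma$-rate with a matching lower bound by \cite{JPR}. For exact solution, Ye \citep{Ye05} gave an interior point method whose cost is polynomial in the size of the MDP and in $\log(1/(1-\gamma))$. He later showed that PI and the simplex method are strongly polynomial for each \emph{fixed} discount factor \citep{Ye11}. The bounds were sharpened in \citep{HMZ,Scherrer}. Faster exact algorithms were recently obtained in \citep{GST}, by a reduction to approximate solvers whose required accuracy depends on $\gamma$.

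When $\gamma$ is part of the input, PI has exponential lower bounds \citep{Fearnley,Hollanders}, now known to hold even with deterministic transitions \citep{ZhongYe}. The random facet rule is subexponential \citep{Kalai,MSW} but not polynomial on MDPs \citep{FHZ}. Strongly polynomial algorithms are known for deterministic MDPs, under both the average and the discounted criterion \citep{Karp,MTZ,PostYe}.

\subsection{Strongly polynomial linear programming}

Tardos \citep{Tardos} and Vavasis and Ye \citep{VY} solve linear programs in time that depends only on the constraint matrix; see also \citep{DHNV}. For an MDP this matrix contains $\gamma$ and the transition probabilities. Allamigeon et al.\ \citep{ADLNV} introduced the \emph{max central path}, which records the largest value of each variable among near-optimal solutions, and gave an interior point method whose cost is governed by the number of linear pieces needed to approximate it. Dadush et al.\ \citep{DKNOV} bounded this number for programs with at most two nonzero entries per column. That class contains deterministic MDPs but not stochastic ones. For general programs the number can be exponential \citep{ABGJ}.

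We also work with the max central path, and we take from this literature the idea of solving a rescaled and rounded program. The difference is that we never bound the number of pieces: one round of our algorithm may pass over arbitrarily many of them. We borrow three further ideas. Repeated tightening of upper bounds is familiar from Chubanov's method \citep{Chubanov}. The count of iterations in Theorem \ref{thm:balance} uses a variant of a lemma of Goemans that appears in \citep{Radzik}. Our one-dimensional search is Megiddo's parametric search \citep{Megiddo}. In addition, Lemma \ref{lem:proximity} is related to the stability of Markov chains under relative perturbations \citep{OCinneide,Solan} and to max-balanced flows \citep{SS}. We prove the versions that we need.

\section{Preliminaries}\label{sec:prelim}

An MDP has a set $\cS$ of $n$ states and a discount factor $\gamma\in[0,1)$. Each state has its own nonempty finite set of actions. We write $\cA$ for the disjoint union of these sets, $m=|\cA|\ge 2$ for its size, and $s(a)$ for the state to which $a$ belongs. Action $a$ gives reward $r_a$ and leads to a state drawn from $p(\cdot|a)$. After a positive affine change of the rewards we may assume that $r_a\in[0,1]$. Inequalities between vectors are coordinatewise.

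The value $V^\pi(s)$ of a policy is its expected discounted reward from $s$, and $V^\star$ is the optimal value. The \emph{gap} of an action is
\[
\Delta_a=V^\star(s(a))-r_a-\gamma\sum_{s'}p(s'|a)V^\star(s')\ \ge 0 ,
\]
and $a$ is \emph{optimal} if $\Delta_a=0$. Every state has an optimal action, and a stationary policy is optimal exactly when it uses only optimal actions \citep[Chapter 6]{Puterman}.

An algorithm is \emph{strongly polynomial} \citep{GLS} if it meets two conditions. It uses a number of additions, subtractions, multiplications, divisions and comparisons that is polynomial in the number of input numbers. On rational input, every number it computes has encoding length polynomial in that of the input. We use two standard results:
\begin{enumerate}[label=(F\arabic*)]
\item A rational linear program can be declared infeasible, declared unbounded, or solved exactly, in time polynomial in its encoding length \citep{Khachiyan,GLS}.
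\item The entries produced by Gauss--Jordan elimination are, up to sign, ratios of minors of the input matrix, and the elimination is strongly polynomial \citep{Edmonds,GLS}.
\end{enumerate}

\subsection{Circulations and the visitation profile}

Let $A\in\mathbb{R}^{\cS\times\cA}$ have entries $A_{sa}=\one\{s=s(a)\}-\gamma p(s|a)$, so that $\Delta=A^\top V^\star-r$. The columns of any deterministic policy form an invertible matrix, so $A$ has rank $n$.

We add a node $0$ and a \emph{restart action}, also denoted by $0$, and define a directed multigraph on $\cS\cup\{0\}$. Each edge $e$ belongs to an action $a(e)$ and has a rate $\lambda_e>0$.
\begin{itemize}
\item An action $a\in\cA$ has an edge from $s(a)$ to $0$ of rate $1-\gamma$. It also has an edge from $s(a)$ to $s'$ of rate $\gamma p(s'|a)$ for each $s'\ne s(a)$ for which this number is positive.
\item The restart action has an edge of rate $1$ from $s(0):=0$ to every state.
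\end{itemize}
The graph is strongly connected, has no loops, and has $E\le (m+1)n$ edges.

A \emph{circulation} is a nonnegative vector $z$, indexed by $\cA\cup\{0\}$, such that the edge flows $\lambda_e z_{a(e)}$ are conserved at every node. Equivalently, $z\ge0$ and $Az=z_0\one$. Here and below, $A$, $r$ and $\Delta$ act on the coordinates in $\cA$. Every circulation satisfies
\begin{equation}\label{eq:mass}
\sum_{a\in\cA}z_a=\frac{nz_0}{1-\gamma},\qquad
\Delta\cdot z=z_0\sum_s V^\star(s)-r\cdot z\le \frac{nz_0}{1-\gamma}.
\end{equation}
The discounted visit counts of a deterministic policy $\pi$, summed over all starting states, form a circulation $x^\pi$ with $x^\pi_0=1$. It is at least $1$ on the actions of $\pi$ and zero on the rest of $\cA$. Summing over $\pi$ gives a strictly positive circulation.

For a \emph{precision} $t>0$, we define the \emph{profile} $Z(t)\in\mathbb{R}^{\cA}$ by
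\begin{equation}\label{eq:profile}
Z_a(t)=\max\big\{z_a:\ z\text{ is a circulation},\ z_0\le t,\ \Delta\cdot z\le 1\big\}.
\end{equation}
Thus $Z_a(t)/t$ is the largest number of discounted visits to $a$ among policies whose total suboptimality is at most $1/t$. This is the primal max central path of \citep{ADLNV}. The following properties are proved in Appendix \ref{app:profile}.

\begin{lemma}\label{lem:profile}
The maximum in \eqref{eq:profile} is attained by a circulation with $z_0=t$. Moreover:
\begin{enumerate}[label=(\roman*)]
\item $0<Z(t)\le Z(t')\le (t'/t)\,Z(t)$ whenever $t\le t'$;
\item $\Delta_aZ_a(t)\le1$ for all $a$, and $Z_a(t)\ge t$ if $\Delta_a=0$.
\end{enumerate}
In particular, $a$ is optimal if and only if $Z_a(t)$ is unbounded as $t\to\infty$.
\end{lemma}

We use the constants
\begin{equation}\label{eq:constants}
\kappa=360m^3,\qquad M=2m\kappa,\qquad K=M\kappa(2E^2)^n,\qquad R=8m^22^nK,\qquad \epsilon=\frac{1}{8mR^2},
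\end{equation}
each of which has $O(n\log m)$ digits. We call $w\in\mathbb{R}^\cA$ an \emph{estimate at precision $t$} if $w\le Z(t)\le\kappa w$.

\section{Main results for discounted MDPs}\label{sec:main}

Our main result is the following. Its proof is in Section \ref{sec:analysis}.

\begin{theorem}\label{thm:main}
There is a deterministic algorithm that, given a discounted MDP with $m$ state-action pairs and any discount factor $\gamma\in[0,1)$, returns the set of all optimal actions. It uses a number of arithmetic operations and comparisons bounded by a polynomial in $m$ alone. On rational input it is strongly polynomial.
\end{theorem}

Choosing one returned action in each state gives an optimal policy, and one linear system then gives $V^\star$.

\medskip
\noindent\textbf{Comparison to \cite{JPR}:} The lower bound of that paper applies to methods that repeatedly shift probability towards the actions that are greedy for the current policy. Our algorithm is not of this kind, since it works on the model and does not produce a sequence of improving policies. The two results together show that the dependence on the horizon belongs to the method, and that it can be removed entirely at a polynomial cost in the size of the MDP.

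\medskip
\noindent\textbf{Comparison to \cite{Ye05,Ye11}:} Those analyses use the fact that the visit counts of the actions of a policy lie between $1$ and $n/(1-\gamma)$. The error must then fall by a factor comparable to this range before the status of a new action is settled, which takes at least order $\log(1/(1-\gamma))$ steps of constant-factor progress. We instead reduce the \emph{logarithm} of an error ratio geometrically. A counting argument then removes the remaining dependence on the numbers.

\medskip
The algorithm maintains an estimate at an increasing precision. To move to a much higher precision, it predicts the profile there (Section \ref{sec:balance}) and checks the prediction (Section \ref{sec:certify}). Section \ref{sec:algorithm} combines the two steps.

\subsection{Approximating the largest circulation}\label{sec:balance}

For a positive vector $u$ of capacities, indexed by $\cA\cup\{0\}$, let
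\[
Y_a(u)=\max\{z_a:\ z\text{ is a circulation},\ z\le u\}>0 .
\]
The \emph{load} of an edge is $f_e=\lambda_eu_{a(e)}$. Its \emph{return load} $g_e$ is the maximum, over directed paths from the head of $e$ to its tail, of the smallest load on the path. All return loads can be found with $O(E+n^3)$ comparisons of loads, by the Floyd--Warshall algorithm.

\medskip
\noindent\textbf{Procedure $\Balance(u)$.} For every action $a\in\cA\cup\{0\}$ compute
\begin{equation}\label{eq:update}
u'_a=\min\Big\{u_a,\ \min_{e:\,a(e)=a}\frac{E\,g_e}{\lambda_e}\Big\}.
\end{equation}
If $u'\ge u/2$, return $u$. Otherwise replace $u$ by $u'$ and repeat.

\begin{theorem}\label{thm:balance}
For every positive $u^0$, the procedure $\Balance(u^0)$ stops after $O(m^2n^2\log^3m)$ updates. It returns a vector $u$ with
\[
Y(u^0)\le u\le(2E^2)^n\,Y(u^0).
\]
\end{theorem}

The proof is in Appendix \ref{app:balance}. The approximation factor is exponential, but its logarithm is polynomial in $m$, and only the logarithm enters the cost of the next step.

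\subsection{Certifying a prediction}\label{sec:certify}

Fix a precision $t$ and a positive guess $u\in\mathbb{R}^\cA$ for $Z(t)$. We consider the primal and dual constraints
\begin{equation}\label{eq:pd}
Az=t\one,\quad z\ge0,\qquad\qquad y=A^\top v-r\ge0\ \text{ for some }v\in\mathbb{R}^\cS,
\end{equation}
in the variables $\xi_a=z_a/u_a$ and $\sigma_a=u_ay_a$.

Run Gauss--Jordan elimination on $A$, one row at a time. In each row choose the pivot column $a$ that maximises $u_a$ times the absolute value of the current entry. Let $J$ be the set of pivot columns, $L=\cA\setminus J$ and $G=A_J^{-1}A_L$. For $j\in J$ and $a\in L$ put
\[
T_{ja}=G_{ja}\frac{u_a}{u_j},\qquad \beta_j=\frac{t\,(A_J^{-1}\one)_j}{u_j},\qquad \varrho_a=u_a\,(G^\top r_J-r_L)_a .
\]
Eliminating $v$ shows that \eqref{eq:pd} is equivalent to
\begin{equation}\label{eq:pair}
\xi_J=\beta-T\xi_L,\qquad \sigma_L=\varrho+T^\top\sigma_J,\qquad \xi,\sigma\ge0 .
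\end{equation}
For any data $d=(T,\beta,\varrho)$, we call a solution of \eqref{eq:pair} a \emph{pair for $d$}. Its \emph{duality gap} $\xi\cdot\sigma$ equals $\beta\cdot\sigma_J+\varrho\cdot\xi_L$, which is linear in the pair.

\medskip
\noindent\textbf{Procedure $\Certify(t,u)$.}
\begin{enumerate}
\item Compute $d$. Reject if one of its entries exceeds $R$ in absolute value.
\item Round each entry of $d$ down to a multiple of $\epsilon$ by binary search, obtaining $\tilde d$.
\item Let $\mathcal{Q}$ be the polyhedron of pairs for $\tilde d$ with duality gap at most $1$. Maximise each of the $2m$ coordinates over $\mathcal{Q}$. Reject if $\mathcal{Q}$ is empty or one of the maxima is infinite. Otherwise let $(\xi,\sigma)$ be the average of the $2m$ maximisers.
\item If all coordinates of $(\xi,\sigma)$ lie in $[1/R,R]$ and $\xi_a\sigma_a\ge1/(16m^3)$ for all $a$, accept and return $w_a=u_a\xi_a/3$. Otherwise reject.
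\end{enumerate}
The programs in step 3 have encoding length polynomial in $m$, whatever the input. By (F1) and (F2), the procedure uses polynomially many operations in $m$. The following lemma is proved in Appendix \ref{app:certify}.

\begin{lemma}\label{lem:certify}
If $\Certify(t,u)$ accepts, it returns an estimate at precision $t$. It accepts whenever $Z(t)/K\le u\le KZ(t)$.
\end{lemma}

\subsection{The algorithm}\label{sec:algorithm}

Let $w$ be an estimate at precision $t$. By Lemma \ref{lem:profile}, the profile of a suboptimal action $a$ cannot grow beyond $1/\Delta_a$. We guess a set $N\subseteq\cA$ of actions whose profile has stopped growing, and we predict the profile at a precision $\tau$ as if these actions were the only obstacle.

\medskip
\noindent\textbf{Procedure $\Try_N(\tau)$.} Set $u^0_0=\tau$. Set $u^0_a=w_a$ for $a\in N$, and $u^0_a=n\tau/(1-\gamma)$ for $a\in\cA\setminus N$. Compute $u=\Balance(u^0)$ and run $\Certify(\tau,u)$ on its coordinates in $\cA$.

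\medskip
The parameter $\tau$ affects the course of this procedure only through comparisons of $\tau$ with computable thresholds. Parametric search can therefore locate a point where acceptance turns into rejection, without any bound on how far away it is. Appendix \ref{app:search} describes the search and proves the next lemma.

\begin{lemma}\label{lem:search}
Given an estimate at precision $t$ and a set $N\subseteq\cA$, there is a procedure $\Search(N)$ that uses polynomially many operations in $m$ and does one of the following:
\begin{enumerate}[label=(\alph*)]
\item it outputs the set of all optimal actions;
\item it returns a precision $t_N\ge t$ and an estimate at $t_N$, such that $\Try_N$ rejects some $\tau\in(t_N,2t_N]$.
\end{enumerate}
\end{lemma}

There are $2^m$ possible guesses, but we only try the prefixes of a list.

\medskip
\noindent\textbf{Main algorithm.} Put the actions of $\cA$ in a list, in any order. Set $t=(1-\gamma)/n$, and let $w$ be the vector returned by $\Try_\emptyset(t)$, which needs no previous estimate. Then repeat the following \emph{round}.
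\begin{enumerate}
\item Run $\Search(N)$ for each of the $m+1$ prefixes $N$ of the list. If one of them outputs the optimal actions, stop.
\item Let $t^\circ$ be the largest precision returned and $w^\circ$ its estimate. Set $t^+=2t^\circ$ and $w^+=\Certify(t^+,w^\circ)$.
\item Move every action with $w^+_a>Mw_a$ to the end of the list, keeping the other actions in order. Replace $(t,w)$ by $(t^+,w^+)$.
\end{enumerate}

\section{Blackwell optimality and average reward}\label{sec:blackwell}

A policy is \emph{Blackwell optimal} if it is optimal for all discount factors sufficiently close to $1$ \citep{Blackwell}. Such a policy also maximises the long-run average reward from every starting state \citep[Chapter 10]{Puterman}. Since the bound of Theorem \ref{thm:main} does not involve $\gamma$, we can run the algorithm with $1-\gamma$ infinitesimal.

\begin{theorem}\label{thm:blackwell}
A deterministic stationary Blackwell-optimal policy of any finite MDP can be computed in strongly polynomial time. Consequently, so can an average-reward optimal policy of any finite MDP, including a multichain one.
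\end{theorem}

The proof is in Appendix \ref{app:blackwell}. The theorem also covers maximising the probability of reaching a set of target states. To see this, make the targets absorbing, and give reward $1$ there and $0$ elsewhere.

\section{Analysis}\label{sec:analysis}

We now prove Theorem \ref{thm:main}. The argument follows the actions whose profile is already close to its ceiling $1/\Delta_a$. The algorithm cannot recognise these actions, but it never moves them, so they gather at the front of the list.

\medskip
\noindent\textbf{Proof of Theorem \ref{thm:main}:} We first check that the algorithm is well defined. At $t=(1-\gamma)/n$, every circulation with $z_0\le t$ satisfies $\Delta\cdot z\le1$ and $z_a\le nt/(1-\gamma)$, by \eqref{eq:mass}. The capacities in $\Try_\emptyset(t)$ therefore satisfy $Y_a(u^0)=Z_a(t)$ for all $a\in\cA$. By Theorem \ref{thm:balance} and Lemma \ref{lem:certify}, this call accepts. In step 2, Lemma \ref{lem:profile} gives $w^\circ\le Z(t^+)\le2\kappa w^\circ$, so that call accepts too. Hence $w$ is always an estimate at precision $t$. By Lemma \ref{lem:search}, the output is correct if the algorithm stops.

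To bound the number of rounds, define the set of \emph{saturated} actions
\[
F(t)=\Big\{a\in\cA:\ \Delta_aZ_a(t)\ge\frac1{2m}\Big\}.
\]
By Lemma \ref{lem:profile}, it can only grow with $t$. Consider a round that starts from $(t,w)$ and does not stop. Let $N$ be the shortest prefix of the list that contains $F(t)$. Call a precision $\tau\ge t$ \emph{calm} if
\begin{equation}\label{eq:calm}
F(\tau)=F(t)\qquad\text{and}\qquad Z_a(\tau)\le M\kappa\,w_a\quad\text{for all }a\in N .
\end{equation}
If $\tau$ is calm, then so is every precision in $[t,\tau]$.

We claim that $\Try_N$ accepts every calm $\tau$. Let $u^0$ be its capacities. If $z$ is feasible in the definition of $Z(\tau)$, then $z/(M\kappa)\le u^0$, by \eqref{eq:calm} on $N$ and by \eqref{eq:mass} outside $N$. Thus
\begin{equation}\label{eq:lower}
Y_a(u^0)\ge\frac{Z_a(\tau)}{M\kappa}\qquad\text{for all }a\in\cA .
\end{equation}
Conversely, let $z\le u^0$ be a circulation and put $D=\Delta\cdot z$. For $a\in N$ we have $\Delta_az_a\le\Delta_aw_a\le\Delta_aZ_a(t)\le1$. If $D>1$, then $z/D$ is feasible in the definition of $Z(\tau)$. An action $a\notin N$ does not belong to $F(\tau)$, so $\Delta_az_a\le D\Delta_aZ_a(\tau)\le D/(2m)$. Summing over all actions gives $D\le m+D/2$. Hence $D\le2m$ in every case, and $z/(2m)$ is feasible in the definition of $Z(\tau)$. Therefore
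\begin{equation}\label{eq:upper}
Y_a(u^0)\le 2m\,Z_a(\tau)\qquad\text{for all }a\in\cA .
\end{equation}
By \eqref{eq:lower}, \eqref{eq:upper} and Theorem \ref{thm:balance}, the vector passed to $\Certify$ lies between $Z(\tau)/K$ and $KZ(\tau)$. Lemma \ref{lem:certify} proves the claim.

By Lemma \ref{lem:search}(b), some $\tau\in(t_N,2t_N]$ is rejected, and so is not calm. Since $t^+\ge2t_N$, the precision $t^+$ is not calm either. There are two cases.

In the first case, $F(t^+)$ is strictly larger than $F(t)$. This happens in at most $m$ rounds.

In the second case, $F(t^+)=F(t)$ and some $b\in N$ has $Z_b(t^+)>M\kappa w_b$. Then $w^+_b\ge Z_b(t^+)/\kappa>Mw_b$, so $b$ is moved. No action $a\in F(t)$ is moved, because
\[
w^+_a\le Z_a(t^+)\le\frac1{\Delta_a}\le2mZ_a(t)\le2m\kappa\,w_a=Mw_a .
\]
After step 3, the actions of $N$ that were not moved form a prefix of the new list. This prefix contains $F(t^+)$ and omits $b$. So the shortest prefix containing the saturated actions has become strictly shorter, and the second case occurs in at most $m$ consecutive rounds.

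It follows that at most $m+(m+1)m$ rounds are completed, and the algorithm stops within $(m+1)^2$ rounds. Each round uses polynomially many operations in $m$, by Lemma \ref{lem:search}. Finally, Lemma \ref{lem:size} in Appendix \ref{app:size} shows that on rational input all numbers have polynomial encoding length. \hfill$\blacksquare$

\section{Conclusion}

We have shown that finite MDPs can be solved exactly in strongly polynomial time, for every discount factor and in the undiscounted limit. The essential use of the MDP structure is in Theorem \ref{thm:balance}. There, conservation of probability guarantees a stationary distribution, which turns an approximately balanced flow into an exact one. General linear programs offer no such guarantee, and our argument does not cover them. Nor does it cover two-player stochastic games, for which we have no counterpart of the linear program \eqref{eq:pd}. It remains open whether the degree of the polynomial can be made small, and whether some method that proceeds by policy improvement is strongly polynomial.

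\newpage
\appendix

\section{Proof of Lemma \ref{lem:profile}}\label{app:profile}

The feasible set in \eqref{eq:profile} is compact by \eqref{eq:mass}. Let $x^\star$ be the circulation of an optimal deterministic policy, so that $x^\star_0=1$ and $\Delta\cdot x^\star=0$. Adding $(t-z_0)x^\star$ to a feasible $z$ keeps it feasible and decreases no coordinate. This proves the first statement.

A small multiple of a strictly positive circulation is feasible, so $Z(t)>0$. The feasible set grows with $t$. If $z$ is feasible at $t'\ge t$, then $(t/t')z$ is feasible at $t$. This proves (i).

Every feasible $z$ has $\Delta_az_a\le\Delta\cdot z\le1$. If $\Delta_a=0$, let $\pi$ be a deterministic policy that uses $a$ and only optimal actions. Then $tx^\pi$ is feasible and $tx^\pi_a\ge t$. This proves (ii). \hfill$\blacksquare$

\section{Proof of Theorem \ref{thm:balance}}\label{app:balance}

We use two lemmas. The first says that an update discards no circulation. The second says that if an update changes little, then the capacities are close to a circulation.

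\begin{lemma}\label{lem:valid}
If $z\le u$ is a circulation and $u'$ is given by \eqref{eq:update}, then $z\le u'$.
\end{lemma}

\begin{proof}
Fix an edge $e$. Let $U$ be the set of nodes reachable from its head along edges of load strictly greater than $g_e$. By the definition of $g_e$, the tail of $e$ is not in $U$, so $e$ enters $U$. Every edge leaving $U$ has load at most $g_e$. The flow of $z$ into $U$ equals its flow out of $U$. Therefore $\lambda_ez_{a(e)}\le Eg_e$.
\end{proof}

\begin{lemma}\label{lem:proximity}
Let $\theta\ge1$ and suppose that $f_e\le\theta g_e$ for every edge. Then there is a circulation $z$ with $(E\theta)^{-n}u\le z\le u$.
\end{lemma}

\begin{proof}
For a nonempty proper set $U$ of nodes, let $f_{\rm in}(U)$ and $f_{\rm out}(U)$ be the total loads of the edges entering and leaving $U$. If $e$ enters $U$, then every path from its head to its tail contains an edge leaving $U$, so $g_e\le f_{\rm out}(U)$. Summing over the entering edges gives
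\begin{equation}\label{eq:cut}
f_{\rm in}(U)\le E\theta\,f_{\rm out}(U).
\end{equation}

Consider the continuous-time Markov chain on the $n+1$ nodes that crosses each edge $e$ at rate $f_e$. It is irreducible, so it has a positive stationary measure $\mu$, which we scale to have maximum $1$. Put $z_a=\mu_{s(a)}u_a$. Stationarity says exactly that $z$ is a circulation, and clearly $z\le u$.

Sort the values of $\mu$ as $1=\mu_{(1)}\ge\dots\ge\mu_{(n+1)}$. For $k\le n$, let $U$ consist of the first $k$ nodes. The flow of $z$ out of $U$ is at least $\mu_{(k)}f_{\rm out}(U)$, and its flow into $U$ is at most $\mu_{(k+1)}f_{\rm in}(U)$. These flows are equal and $f_{\rm out}(U)>0$. So \eqref{eq:cut} gives $\mu_{(k+1)}\ge\mu_{(k)}/(E\theta)$. Hence $\mu\ge(E\theta)^{-n}$.
\end{proof}

Let $u^0\ge u^1\ge\cdots$ be the iterates of \eqref{eq:update}, and write $Y=Y(u^0)$. By Lemma \ref{lem:valid}, $u^k\ge Y$ for all $k$. Define
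\[
\delta_k=\max_a\log_2\frac{u^k_a}{u^{k+1}_a},\qquad \Phi_k=\sum_a\log_2\frac{u^k_a}{Y_a}\ \ge0 ,
\]
where $a$ ranges over $\cA\cup\{0\}$. The procedure returns $u^k$ at the first $k$ with $\delta_k\le1$.

\medskip
\noindent\textbf{Accuracy:} By \eqref{eq:update}, the loads of $u^k$ satisfy $f_e\le2^{\delta_k}Eg_e$ for every edge. Lemma \ref{lem:proximity} gives a circulation $z\le u^k\le u^0$ with $z\ge(2^{\delta_k}E^2)^{-n}u^k$. Since $z\le Y$,
\begin{equation}\label{eq:prox}
u^k\le(2^{\delta_k}E^2)^n\,Y .
\end{equation}
When $\delta_k\le1$ this is the claimed bound.

\medskip
\noindent\textbf{Contraction on the logarithmic scale:} Put $\Lambda=(m+1)n(1+2\log_2E)$. As long as the procedure has not stopped we have $\delta_k>1$, and \eqref{eq:prox} gives $\Phi_k\le\Lambda\delta_k$. Also $\delta_k\le\Phi_k-\Phi_{k+1}$. Hence
\[
\Phi_{k+1}\le(1-1/\Lambda)\,\Phi_k\qquad\text{and}\qquad \delta_k\le\Phi_k\le\Lambda\delta_k .
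\]
Let $j=\lceil\Lambda\ln(2\Lambda)\rceil$. If the procedure has not stopped by iteration $k+j$, then
\begin{equation}\label{eq:halving}
\delta_{k+j}\le(1-1/\Lambda)^j\Lambda\,\delta_k\le\delta_k/2 .
\end{equation}

\medskip
\noindent\textbf{Counting the iterations:} Every return load is the load of some edge. So an update either keeps $u_a$ or replaces it by $Eu_b\lambda_{e'}/\lambda_e$, for some action $b$ and edges $e,e'$. By induction, $u^k_a$ is a single coordinate of $u^0$ times at most $3k$ factors of the form $E$ or $\lambda_e^{\pm1}$. Therefore $\delta_k$ is an integer combination of the $E+m+2$ fixed real numbers
\[
\log_2u^0_a,\qquad \log_2\lambda_e,\qquad \log_2E ,
\]
with coefficients of absolute value at most $6k+5$.

Suppose that the procedure has not stopped by iteration $(q-1)j$. By \eqref{eq:halving}, each of the positive numbers $\delta_0,\delta_j,\dots,\delta_{(q-1)j}$ exceeds the sum of all the later ones. Their $2^q$ subset sums are thus distinct. Each subset sum is an integer combination of the same $E+m+2$ numbers, with coefficients of absolute value at most $11q^2j$. Consequently
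\[
2^q\le(22q^2j+1)^{E+m+2}.
\]
Since $E=O(mn)$ and $j=O(mn\log^2m)$, this forces $q=O(mn\log m)$. The number of updates is therefore $O(m^2n^2\log^3m)$. \hfill$\blacksquare$

\section{Proof of Lemma \ref{lem:certify}}\label{app:certify}

\subsection{Properties of pairs}

Let $(\xi,\sigma)$ and $(\xi',\sigma')$ be pairs for the same data. Subtracting the equations \eqref{eq:pair} shows that $(\xi-\xi')\cdot(\sigma-\sigma')=0$, that is,
\begin{equation}\label{eq:orth}
\xi'\cdot\sigma+\xi\cdot\sigma'=\xi\cdot\sigma+\xi'\cdot\sigma' .
\end{equation}
All the terms in these inner products are nonnegative. We draw two consequences for a solution $(z,y)$ of \eqref{eq:pd} with duality gap $\eta=z\cdot y$:
\begin{equation}\label{eq:sandwich}
\Delta\cdot z\le\eta,\qquad\qquad Z_a(t)\,y_a\le1+\eta\quad\text{for all }a .
\end{equation}
For the first, apply \eqref{eq:orth} to $(z,y)$ and the solution $(tx^\star,\Delta)$, whose duality gap is zero. For the second, apply it to $(z,y)$ and $(z',\Delta)$, where $z'$ attains $Z_a(t)$ and has $z'_0=t$.

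\begin{lemma}\label{lem:transfer}
Suppose that $d$ and $d'$ differ by at most $\epsilon$ in every entry. If $d$ has a pair with all coordinates in $[1/R,R]$, then $d'$ has a pair whose coordinates are between $3/4$ and $5/4$ times those of the first.
\end{lemma}

\begin{proof}
Keep $\xi_L$ and $\sigma_J$, and define $\xi_J$ and $\sigma_L$ by the equations \eqref{eq:pair} for $d'$. Each coordinate changes by at most $\epsilon(1+mR)\le2mR\epsilon=1/(4R)$, which is at most a quarter of its value.
\end{proof}

\begin{lemma}\label{lem:pivot}
The matrix $T$ computed by $\Certify$ has entries of absolute value at most $2^{n-1}$.
\end{lemma}

\begin{proof}
Let $j_1,\dots,j_k$ be the first $k$ pivot columns. Let $A^{(k)}$ be the matrix after these pivots, with the pivot entries scaled to $1$. For $i\le k$ put $T^{(k)}_{ia}=A^{(k)}_{ia}u_a/u_{j_i}$. The pivot rule gives $|T^{(k)}_{ka}|\le1$. For $i<k$, the elimination gives
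\[
T^{(k)}_{ia}=T^{(k-1)}_{ia}-T^{(k-1)}_{ij_k}\,T^{(k)}_{ka}.
\]
By induction $|T^{(k)}_{ia}|\le2^{k-1}$, and $T$ is a submatrix of $T^{(n)}$.
\end{proof}

\subsection{An accepted answer is correct}

Suppose that the procedure accepts with $(\xi,\sigma)$. This point lies in $\mathcal{Q}$, by convexity. Lemma \ref{lem:transfer} turns it into a pair for the exact data $d$, and hence into a solution $(z,y)$ of \eqref{eq:pd}. This solution satisfies
\[
\tfrac34u_a\xi_a\le z_a\le\tfrac54u_a\xi_a,\qquad z\cdot y\le\tfrac{25}{16}\le2,\qquad z_ay_a\ge\frac{9}{16}\cdot\frac1{16m^3}\ge\frac1{32m^3}.
\]
By \eqref{eq:sandwich}, $z/2$ is feasible in \eqref{eq:profile}. So $Z_a(t)\ge\frac38u_a\xi_a\ge w_a$. By \eqref{eq:sandwich} again,
\[
Z_a(t)\le\frac3{y_a}\le96m^3z_a\le120m^3u_a\xi_a=\kappa w_a .
\]

\subsection{A good guess is accepted}

Suppose that $Z(t)/K\le u\le KZ(t)$. The polytope $\{z\ge0:Az=t\one\}$ contains a positive point. The function $r\cdot z+\frac1{2m}\sum_a\ln z_a$ therefore has a positive maximiser $z^c$ on it. The Lagrange conditions give $y^c$ such that $(z^c,y^c)$ solves \eqref{eq:pd} and $z^c_ay^c_a=1/(2m)$ for all $a$. Its duality gap is $1/2$, so \eqref{eq:sandwich} yields $z^c\le Z(t)\le3mz^c$.

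The corresponding pair for $d$ thus has $\xi^c_a\in[1/(3mK),K]$ and $\sigma^c_a=1/(2m\xi^c_a)$. All its coordinates lie in $[1/(3mK),2K]$. By \eqref{eq:pair} and Lemma \ref{lem:pivot}, every entry of $d$ is at most $2K(1+m2^{n-1})\le R$ in absolute value. So step 1 does not reject.

Lemma \ref{lem:transfer} now gives a pair $(\tilde\xi,\tilde\sigma)$ for $\tilde d$ with
\[
\tilde\xi\cdot\tilde\sigma\le\frac{25}{32},\qquad \tilde\xi_a\tilde\sigma_a\ge\frac1{4m},\qquad \tilde\xi_a,\tilde\sigma_a\ge\frac1{4mK}.
\]
This pair belongs to $\mathcal{Q}$. Applying \eqref{eq:orth} to it and to any other point of $\mathcal{Q}$ shows that all coordinates on $\mathcal{Q}$ are at most $8mK\le R$. So step 3 does not reject.

Finally, the average $(\xi,\sigma)$ of the $2m$ maximisers is at least $(\tilde\xi,\tilde\sigma)/(2m)$. Its coordinates are therefore at least $1/(8m^2K)\ge1/R$, and $\xi_a\sigma_a\ge1/(16m^3)$. So step 4 accepts. \hfill$\blacksquare$

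\section{Proof of Lemma \ref{lem:search}}\label{app:search}

Fix $t$, $w$ and $N$. All ties in $\Try_N$ are broken by a fixed rule, and its linear programs are solved by a fixed deterministic algorithm. By Theorem \ref{thm:balance} and Section \ref{sec:certify}, the number of operations in $\Try_N(\tau)$ is bounded by a polynomial $C(m)$ that does not depend on $\tau$.

\medskip
\noindent\textbf{Dependence on $\tau$:} Fix the outcomes of the comparisons made so far. Call a quantity \emph{simple} if it then has the form $\alpha$ or $\alpha\tau$, with $\alpha$ independent of $\tau$. The initial capacities are simple. By \eqref{eq:update}, so are all loads, return loads and later capacities. The comparisons in $\Balance$, and those that select the pivots in $\Certify$, are between two simple quantities.

Each entry of $d$ has the form $\alpha\tau^i$ with $i\in\{-1,0,1\}$, and it is compared only with constants. The rounded data $\tilde d$ are determined by the outcomes of these comparisons. So are $\xi$ and the decision to accept. The returned coordinates $u_a\xi_a/3$ are therefore simple.

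Thus each comparison either has the same outcome for all $\tau>0$, or amounts to comparing $\tau$ with a positive threshold. The threshold can be computed from the coefficients.

\medskip
\noindent\textbf{The search:} We maintain an open interval $(\ell,h)$, initially $(t,\infty)$, with two properties. We hold an estimate at precision $\ell$, and either $h=\infty$ or $\Try_N(h)$ rejects.

We simulate $\Try_N(\tau)$ for an unspecified $\tau\in(\ell,h)$, storing quantities by their coefficients and exponents. When a comparison has a threshold $\theta\in(\ell,h)$, we run $\Try_N(\theta)$ in full. If that run accepts, we set $\ell=\theta$ and keep its output, which is an estimate by Lemma \ref{lem:certify}. If it rejects, we set $h=\theta$. The comparison now has a single outcome on $(\ell,h)$, and the simulation continues.

The interval is never empty, and the simulation agrees with the actual run at each of its points. So the simulation ends after at most $C(m)$ steps, and the total cost is $O(C(m)^2)$. At the end, $\Try_N$ follows the same course for all $\tau\in(\ell,h)$. There are three cases.
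\begin{itemize}
\item It rejects on $(\ell,h)$. We return $t_N=\ell$. Some point of $(\ell,2\ell]$ is rejected, so (b) holds.
\item It accepts on $(\ell,h)$ and $h<\infty$. We return $t_N=\max\{\ell,h/2\}$, with the stored estimate if $t_N=\ell$ and with the output of $\Try_N(t_N)$ otherwise. The point $h\in(t_N,2t_N]$ is rejected, so (b) holds.
\item It accepts on $(\ell,\infty)$. Its output has coordinates $\alpha_a\tau^{i_a}$ with $\alpha_a>0$ and $i_a\in\{0,1\}$, and this is an estimate at every precision $\tau>\ell$. Hence $Z_a(\tau)$ is unbounded exactly when $i_a=1$. By Lemma \ref{lem:profile}, $\{a:i_a=1\}$ is the set of optimal actions. We output it, so (a) holds. \hfill$\blacksquare$
\end{itemize}

\section{Size of the numbers}\label{app:size}

Call a nonzero number \emph{elementary} if it is one of the following:
\begin{itemize}
\item a minor of the matrix $\begin{pmatrix}A&\one\\ r^\top&0\end{pmatrix}$;
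\item a rate $\lambda_e$, which includes $1-\gamma$;
\item a rational number whose encoding length is at most a fixed polynomial in $m$.
\end{itemize}
We take this polynomial large enough to cover the constants \eqref{eq:constants}, the multiples of $\epsilon$ in $[-R,R]$, and all numbers in steps 3 and 4 of $\Certify$ that are computed from $\tilde d$. The \emph{length} of a nonzero number is the least number of factors needed to write it as a product of elementary numbers and their inverses.

\begin{lemma}\label{lem:size}
Every nonzero number that the main algorithm stores or compares has length polynomial in $m$. On rational input, every number it computes has polynomial encoding length.
\end{lemma}

\begin{proof}
By (F2) and Cramer's rule, the entries met in the elimination are ratios of minors of the displayed matrix, up to sign. So are the entries of $G$, $A_J^{-1}\one$ and $G^\top r_J-r_L$.

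Suppose that $t$ and all coordinates of $w$ have length at most $k$ at the start of a round. Below, $P$ denotes a sufficiently large polynomial in $m$, independent of $k$. By the last part of Appendix \ref{app:balance}, every capacity and load in $\Try_N(\tau)$ is either $\tau$ or a \emph{single} coordinate of $w$, multiplied by a number of length at most $P$. The same holds for the quantities compared when selecting pivots, and for the returned estimate.

A threshold arises in one of three ways.
\begin{itemize}
\item Two of the quantities just listed are compared, and exactly one of them contains $\tau$.
\item An entry of $T$ or $\beta$ is compared with a constant. Such an entry is a ratio of two quantities of the same form, and a threshold arises only if exactly one of them contains $\tau$.
\item An entry of $\varrho$ that contains $\tau$ is compared with a constant.
\end{itemize}
In each case the threshold is either $1$ or a single coordinate of $w$, multiplied by a number of length $O(P)$. So all precisions tried in the round, and all estimates returned, have length at most $k+O(P)$. Step 2 of the round adds $O(1)$ to this. All other stored or compared numbers have length $O(k+P)$.

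The lengths thus grow additively, by $O(P)$ per round. They start at $O(P)$, and there are at most $(m+1)^2$ rounds. This proves the first statement. On rational input every elementary number has polynomial encoding length. The remaining intermediate numbers occur within Gaussian elimination and the solution of the rounded programs, and they are covered by (F2) and (F1).
\end{proof}

\section{Proof of Theorem \ref{thm:blackwell}}\label{app:blackwell}

Write $\gamma=1-\varepsilon$ and treat $\varepsilon$ as an indeterminate. The graph of Section \ref{sec:prelim} is the same for all $\varepsilon\in(0,1)$. Every elementary number is a polynomial in $\varepsilon$ of degree at most $n$. The coefficients of a minor can be computed in strongly polynomial time, by evaluating it at $n+1$ integer points and interpolating.

We simulate the main algorithm, storing each number as a product of elementary numbers and their inverses. The proof of Lemma \ref{lem:size} provides such products with polynomially many factors. Each comparison therefore asks for the sign of a rational function of $\varepsilon$ whose numerator and denominator have polynomial degree. Their coefficients are obtained with polynomially many operations, and have polynomial encoding length on rational input. We answer the comparison with the sign that holds for all sufficiently small $\varepsilon>0$, which is read from the lowest-order nonzero coefficients.

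Any finite initial part of this simulation agrees with the actual run for all sufficiently small $\varepsilon>0$. By Theorem \ref{thm:main}, the simulation therefore ends after polynomially many steps in $m$. Its output is the set of optimal actions for every $\gamma$ in some interval $(\gamma_0,1)$. A deterministic policy that uses only these actions is optimal for all such $\gamma$. It is therefore Blackwell optimal, and hence average-reward optimal. \hfill$\blacksquare$

\end{document}
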